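\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newcommand{\proof}{\noindent {\bf Proof.} }
\newcommand{\qed}{\quad $\Box$ \medskip}
\newcommand{\bdd}{\partial}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\begin{document}
\title{Exceptional Dehn surgery on knots with Conway spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\footnotetext[1]{Mathematics subject classification (2020): {\em 57K10, 57K32.}}
\footnotetext[2]{Keywords and phrases: Conway spheres, exceptional Dehn
  surgery, toroidal surgery}

\begin{abstract}
  We classify the exceptional surgeries on all hyperbolic knots in
  $S^3$ that have an essential Conway sphere.  Wu found that just three
  such knots are arborescent and have an exceptional surgery.  Without
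  the arborescent hypothesis the answer is an infinite family $K(p,q)$,
  indexed by unordered pairs of odd integers with $|p|,|q|\geq 3$.  The
  only exceptional slope of $K(p,q)$ is $(p+q)/2$, and the surgered
  manifold is the union of the figure-eight knot exterior and a Seifert
  fiber space over the disk with two singular fibers, of orders $|p|$
  and $|q|$.
\end{abstract}

\section{Introduction}

Let $K$ be a knot in $S^3$, with exterior $E(K)$.  In this paper a {\it
Conway sphere\/} is always essential: it is a sphere $S$ meeting $K$
transversely in four points, with $S\cap E(K)$ incompressible in
$E(K)$.  We write $K(\delta)$ for the result of surgery along a slope
$\delta$.  If $K$ is hyperbolic and $\delta$ is not the meridian, the
surgery is {\it exceptional\/} when $K(\delta)$ is not hyperbolic.  By
geometrization, $K(\delta)$ is then reducible, toroidal, or a small
Seifert fiber space.

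Wu [Wu2, Theorem 1.1] proved that among the arborescent knots with a
Conway sphere exactly three have an exceptional surgery, the slopes
being $3$, $0$ and $-3$.  The classification has since been completed
for all arborescent knots and all alternating knots; see [BW, Wu3, Me]
and, for the final step, Ichihara and Masai [IM].  Less was known about
an arbitrary hyperbolic knot with a Conway sphere.  Its nontrivial
surgeries contain essential laminations [Wu1], so they are irreducible
and have infinite fundamental group, and by Lidman, Moore and Zibrowius
[LMZ] they are not L-spaces.  We determine all exceptional surgeries on
these knots, with no assumption on the two tangles.

For $q$ odd, let $T_q$ be the tangle obtained from the 3-braid
$(\sigma_1\sigma_2\sigma_1)^q$ by closing its third strand.  Let
$K(p,q)$ be the knot formed by joining $T_p$ to a copy of $T_q$ which
has been given a quarter turn.  See Definitions 2.1 and 2.3.

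\begin{thm}
  Suppose $K$ is a hyperbolic knot in $S^3$ with a Conway sphere, and
  $\delta$ is a slope other than the meridian.  Then $K(\delta)$ is
  non-hyperbolic if and only if there are odd integers $p,q$ with
  $|p|,|q|\geq 3$ such that $K$ is isotopic to $K(p,q)$ and
  $\delta=(p+q)/2$.
\end{thm}

\begin{thm}
  Let $p,q$ be odd, with $|p|,|q|\geq 3$.

  (1) $K(p,q)$ is hyperbolic and has a Conway sphere, and $(p+q)/2$ is
  its only exceptional slope.

  (2) The surgered manifold is the union, along an incompressible
  torus, of the figure-eight knot exterior and a Seifert fiber space
  over the disk with two singular fibers, of orders $|p|$ and $|q|$.
  The least number of points in which an incompressible torus meets the
  core of the surgery is four.

  (3) The isotopy class of $K(p,q)$ determines, and is determined by,
  the unordered pair $\{p,q\}$.  The knot is arborescent if and only if
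  $|p|=|q|=3$.
\end{thm}

Wu's knots are $K(3,3)$, $K(3,-3)$ and $K(-3,-3)$.  His classification
is used only for the last assertion of (3).  The theorems show that a
hyperbolic knot with a Conway sphere has at most one exceptional
surgery, and that no nontrivial surgery on it is a Seifert fiber space
or a graph manifold.  By the orbifold theorem, a hyperbolic knot whose
double branched cover is not hyperbolic is a 2-bridge or Montesinos
knot, or has a Conway sphere (see the introduction of [LMZ]).  Together
with the work cited above, Theorem 1.1 therefore classifies the
exceptional surgeries on all hyperbolic knots with non-hyperbolic double
branched cover.  An infinite family of toroidal surgeries requiring four
intersection points, as in (2), was constructed earlier by
Eudave-Mu\~noz [EM].

Several of our tools are Wu's.  The choice of a good string in each
tangle and the branched surface of Section 3 come from [Wu1].  The index
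count and the way Seifert fibered surgeries are excluded come from
[Wu2], and our Lemma 5.1 corresponds to Lemmas 5.6 and 5.7 there.  The
main new step is in Section 4.  In [Wu2] the pieces of a punctured torus
are assembled from disks in rational tangles, which are not available
here.  We show instead that one disk of index zero forces a string of
the tangle to be a torus knot, and then compare the pieces with the
Seifert fibration of the exterior of that string.

Section 2 describes the tangles $T_q$ and proves that the knots $K(p,q)$
are hyperbolic.  Section 3 reduces Theorem 1.1 to a problem about
surfaces of index zero in tangle spaces, and Section 4 finds the
boundaries of all such surfaces.  In Section 5 we decide when two of
them can be glued, and compute the slope.  Section 6 identifies the
surgered manifold and finishes both proofs.

We write $N(\cdot)$ for a regular neighborhood, $|\cdot|$ for the number
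of components, and $M|F$ for $M$ cut along $F$.  Homeomorphisms between
tangles preserve the orientation of the ball.

\section{M\"obius bands in tangle spaces}

A {\it tangle\/} $T=(B,t_U\cup t_V)$ is a ball $B\subset S^3$ with two
disjoint properly embedded arcs.  Its {\it tangle space\/} $X$ is the
closure of $B-N(t_U\cup t_V)$.  It is irreducible, and $\bdd X=P\cup
U\cup V$, where $P\subset\bdd B$ is a four-punctured sphere and $U,V$
are the annuli around $t_U,t_V$.  The letters $u,u'$ denote the ends of
$t_U$, and also the corresponding components of $\bdd P$.  Likewise
$v,v'$ denote the ends of $t_V$.  Put $X^+=X\cup N(t_U)$.  This is the
exterior of a knot in $S^3$, whose meridian is the core $m$ of $V$.

\begin{defn} {\rm
  Let $q$ be odd.  We draw a diagram in the equatorial disk of $B$,
  whose boundary is the {\it equator\/} $C$.  Give a vertical ribbon $q$
  right-handed half twists, so that its left edge, midline and right
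  edge form the braid $(\sigma_1\sigma_2\sigma_1)^q$.  Join the upper
  right end to the lower right end by a crossingless arc on the right.
  Extend the upper left, upper middle, lower middle and lower left ends
  to points $v,u,u',v'$, which lie on $C$ in this cyclic order.  The
  resulting tangle is $T_q$.}
\end{defn}

Let $\Omega$ be the union of the ribbon and the three regions of the
diagram adjacent to the arcs $vu$, $uu'$, $u'v'$ of $C$.  This is an
unknotted M\"obius band with $q$ half twists.  It meets $\bdd B$ in an
arc $\omega$, its boundary is $\omega\cup t_V$, and $t_U$ is an
essential arc in it.  Thus $t_U$ is unknotted and $t_V$ has the knot
type of the $(2,q)$ torus knot.  In particular $T_q$ determines $q$ if
$|q|\geq 3$.  Cutting $X$ along the disk $\Omega\cap X$ gives the
exterior of $\Omega$ in $S^3$, a solid torus.  So $X$ is a handlebody.

\begin{lemma}
  Let $T$ be a tangle, and let $\Omega\subset B$ be a M\"obius band
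  meeting $\bdd B$ in an arc $\omega$, such that $\bdd\Omega=\omega\cup
  t_V$ and $t_U$ is an essential arc of $\Omega$.  If the exterior of
  $\Omega$ in $S^3$ is a solid torus, then for some odd $q$ there is a
  homeomorphism $T\to T_q$ taking $\Omega$ to the band described above.
\end{lemma}

\proof Enlarge $\Omega$ by a small half disk attached along $\omega$ in
the complementary ball $B'$, and do the same in the model.  The enlarged
band has unknotted core, so it is isotopic to the enlarged model band
for some $q$.  In both cases $B'$ is a regular neighborhood of a
boundary point of the band, meeting the band in a standard half disk.
By uniqueness of regular neighborhoods we may match the balls as well.
Finally, two essential arcs of a M\"obius band with the same endpoints
are isotopic rel boundary.  So an isotopy of $\Omega$ preserving
$\omega$, extended over $B$, matches the two copies of $t_U$. \qed

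\begin{defn} {\rm
  Glue $T_p$ to $T_q$ by an orientation reversing homeomorphism of their
  boundary spheres which takes equator to equator and endpoints to
  endpoints, in such a way that the strings form a single circle.  This
  knot is $K(p,q)$.}
\end{defn}

Up to isotopy such a gluing map is determined by its effect on the four
endpoints.  Of the eight possibilities, four give a knot.  Rotation by
$\pi$ about the horizontal axis of the diagram preserves $T_q$, $\Omega$
and $C$, and induces the permutation $(u\,u')(v\,v')$.  The rotations of
the two tangles generate a group of order four which permutes the four
gluings transitively.  Hence $K(p,q)$ is well defined, and
$K(p,q)=K(q,p)$.  Note that the knot passes through the four endpoints
in their cyclic order on $C$.  So if it runs from $u$ to $u'$ along
$t_U$, then it runs from $v'$ to $v$ along $t_V$.

\begin{lemma}
  If $|p|,|q|\geq 3$, then the gluing sphere is a Conway sphere for
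  $K=K(p,q)$, and $K$ is hyperbolic.
\end{lemma}

\proof Let $X$ be either tangle space.  The meridians $\mu_U,\mu_V$ form
a basis of $H_1(X)$.  A curve on $P$ around one puncture has class
$\pm\mu_U$ or $\pm\mu_V$.  A curve separating $u,u'$ from $v,v'$ has
class $0$, and any other noncontractible simple closed curve has class
$\pm\mu_U\pm\mu_V$.  A compressing disk for $P$ would therefore separate
the strings, making a nontrivial torus knot group a free factor of the
free group $\pi_1(X)$.  So $P$ is incompressible.  It follows that $K$
is neither trivial nor a torus knot, since the meridian of such a knot
is not a boundary slope.

Let $A$ be an incompressible annulus in $X$ with $\bdd A\subset P$.  Its
boundary curves are disjoint and homologous up to sign.  By the list
above they cobound an annulus $A'\subset\bdd X$, which either lies in
$P$ or is a neighborhood of $U$ or $V$.  Since $X$ is a handlebody,
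$A\cup A'$ bounds a solid torus in $X$.  A component of $\bdd A'$ bounds
a disk in the complementary ball.  As $S^3$ contains no punctured lens
space, $A'$ runs only once along the solid torus.  Hence $A$ is parallel
to $A'$.

Now let $Z$ be an incompressible torus in $E(K)$ meeting $P$ minimally.
It does not lie in a handlebody, so $P$ cuts it into incompressible
annuli, none parallel into $P$.  Each is thus parallel to one of the
four annuli of $\bdd E(K)$, and those parallel to the same annulus are
nested.  The innermost ones fit together into a boundary parallel torus,
which must be $Z$.  By Thurston's theorem [Th], $K$ is hyperbolic. \qed

\section{Index of punctured tori}

In Sections 3--5, $K$ is a hyperbolic knot and $S$ is a fixed Conway
sphere.  The surface $P=S\cap E(K)$ cuts $E(K)$ into tangle spaces
$X_1,X_2$, and $X$ stands for either one.  An incompressible torus in
$X$ would be parallel to $\bdd E(K)$, and $P$ would lie in the product
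region, which is impossible.  So $X$ contains no incompressible torus.
Consequently, {\it if $\bdd X$ is compressible then $X$ is a
handlebody\/}: cutting along an essential disk leaves irreducible
manifolds bounded by compressible tori.

Call $U$ {\it good\/} if $P\cup V$ is incompressible in $X$, and call
$V$ good if $P\cup U$ is.  The next lemma is essentially contained in
[Wu1, Section 2] and [Wu2, Section 6].  It uses the following theorem of
Gordon [Go, Theorem 1].  Let $c_1,\dots,c_k$ be disjoint curves on the
boundary of a handlebody, and suppose that attaching 2-handles along any
subset of them gives a handlebody.  Then there are disjoint disks
$D_1,\dots,D_k$ in the handlebody with $|\bdd D_i\cap c_j|=\delta_{ij}$.

\begin{lemma}
  At least one of $U,V$ is good.  If $U$ is good, then the boundary of
  each essential disk in $X$ crosses the core of $U$ at least twice, and
  $X$ is not an $I$-bundle with vertical boundary $U$.
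\end{lemma}

\proof Suppose neither annulus is good.  Then $X$ is a handlebody, and
each annulus misses an essential disk, hence misses a nonseparating one.
Attaching a 2-handle along either annulus gives a knot exterior
containing a nonseparating disk, that is, a solid torus.  Attaching both
gives $B$.  Let $D_U,D_V$ be the disks supplied by Gordon's theorem.
The frontier of $N(D_U\cup U)$ compresses $P$, a contradiction.

Let $U$ be good.  No essential disk misses $U$.  If a disk $D$ crossed
$U$ once, the frontier of $N(D\cup U)$ would be an essential disk
missing $U$.  If $X$ were an $I$-bundle with vertical boundary $U$, the
base would have one boundary component and Euler characteristic $-1$,
and would be nonorientable because $P\cup V$ is connected.  Capping off
the zero section with a meridian disk of $t_U$ would give a Klein bottle
in $S^3$. \qed

Name the annuli $U_i,V_i$ of $X_i$ so that $U_i$ is good.  Orient $K$
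and number the components of $\bdd P$ so that
$$U_1,\ U_2,\ V_1,\ V_2 \quad\mbox{run from}\quad 1\mbox{ to }2,\quad
2\mbox{ to }3,\quad 3\mbox{ to }4,\quad 4\mbox{ to }1,$$
respectively.

We recall what is needed about branched surfaces; see [Wu4, Sections 1
and 2] for this formulation.  Let ${\cal B}$ be a closed branched
surface in a closed orientable 3-manifold $M$.  Suppose that ${\cal B}$
has no disk branch, contains no sphere and carries no torus.  Suppose
also that its exterior is irreducible, has no monogon, and has
incompressible horizontal boundary without sphere components.  Then
${\cal B}$ fully carries an essential lamination [Li, Theorem 1], so $M$
is irreducible and $\pi_1(M)$ is infinite [GO].  If moreover some
component of the exterior is not an $I$-bundle whose $\bdd I$-bundle is
its horizontal boundary, then $M$ is not a small Seifert fiber space
[Br].

\begin{lemma}
  If $K(\delta)$ is an exceptional surgery, then it is toroidal.
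\end{lemma}

\proof Let $J$ be the solid torus attached in the surgery.  Three sheets
of the complex $P\cup\bdd E(K)$ meet along each circle of $\bdd P$.
Smooth it to a branched surface ${\cal B}$ in $K(\delta)$, with the cusp
at circle $1$ in $X_1$, the cusp at circle $2$ in $X_2$, and the cusps
at circles $3,4$ in $J$.  The branches are $P$ and four annuli, so there
is no disk branch and no sphere.  A carried torus would have weight zero
on $P$.  The branch equations at $3$ and $4$ would then give weight zero
on $U_2,V_1,V_2$, and the equation at $1$ would give weight zero on
$U_1$.  So no torus is carried.

The exterior of ${\cal B}$ consists of the two $X_i$, with vertical
boundary isotopic to $U_i$, and of $J$, with two vertical annuli
parallel to the meridian of $K$.  The horizontal annuli of $J$ are
incompressible because $\delta$ is not the meridian.  There is no
monogon in $J$, since a curve on $\bdd J$ crosses the cusps an even
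number of times.  Lemma 3.1 gives the remaining conditions.  Thus
$K(\delta)$ is irreducible and is not a small Seifert fiber space. \qed

\begin{defn} {\rm
  Let $U$ be good.  A {\it product disk\/} is an essential disk in $X$
  meeting $U$ in two spanning arcs.  A properly embedded surface
  $G\subset X$ is {\it flat of degree $n>0$\/} if

  (a) it meets each of $U$ and $V$ in $n$ spanning arcs, and meets $P$
  in essential arcs and noncontractible circles; and

  (b) each component is a product disk or an annulus disjoint from $U$.}
\end{defn}

By an outermost arc argument, (a) implies that every component of $\bdd
G$ is essential on $\bdd X$, and that $\bdd G$ meets the cores of $U$
and $V$ minimally.

Suppose $K(\delta)$ is toroidal.  Choose an incompressible torus meeting
the core of $J$ in the least possible number of points, and let $F$ be
its intersection with $E(K)$.  Since $K$ is hyperbolic, $\bdd
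F\neq\emptyset$, and by minimality $F$ is incompressible and
$\bdd$-incompressible.  As usual, we may isotope $F$ so that $\bdd F$
meets $\bdd P$ minimally and every arc and circle of $F\cap P$ is
nontrivial on both surfaces.

\begin{lemma}
  The slope $\delta$ is an integer, and each $F\cap X_i$ is flat of
  degree $n=|\bdd F|$.
\end{lemma}

\proof Let $k=|\bdd F|$, let $d\geq 1$ be the distance from $\delta$ to
the meridian, and put $n=kd$.  Condition (a) holds.  Following [Wu2],
define the index of a component $G$ of $F\cap X_i$ to be
$\chi(G)-\frac12|G\cap U_i|$.  By Lemma 3.1 every index is at most zero.
There are $2n$ arcs in $F\cap P$ and $2n$ arcs in $F\cap(U_1\cup U_2)$,
so the sum of the indices is
$$(\chi(F)+2n)-n=k(d-1)\geq 0.$$
Hence $d=1$ and every index vanishes.  As $F$ is orientable, this gives
(b). \qed

\section{Flat surfaces in tangle spaces}

In this section $U$ is good and $\Sigma=P\cup V$.  A product disk $D$
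extends, by a band in $N(t_U)$ containing $t_U$, to a properly embedded
surface $\hat D\subset X^+$.  This is an annulus if $\bdd D$ crosses $U$
in opposite directions, and a M\"obius band otherwise.  We identify
$X^+|\hat D$ with $X|D$.

\begin{lemma}
  Let $D$ be a product disk.  Then $X^+$ has a Seifert fibration over
  the disk with two singular fibers, in which each component of
  $\bdd\hat D$ is a fiber.  A fiber on $\bdd X^+$ has algebraic
  intersection number $\pm1$ with $m$.  Moreover:

  (1) If $D$ separates $X$, then $\hat D$ is an annulus and $X|D$ is a
  pair of solid tori.  Each of the two arcs of $\bdd D\cap\Sigma$ meets
  $m$.

  (2) If $D$ does not separate, then $\hat D$ is a M\"obius band and
  $|\bdd D\cap m|$ is odd.  The manifold $X|D$ is a solid torus, along
  which the frontier of $N(\hat D)$ runs at least three times.
\end{lemma}

\proof Since $\bdd X$ is compressible, $X$ is a handlebody of genus two,
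and each component $W$ of $X|D$ is a solid torus.  Both arcs of $\bdd
D\cap\Sigma$ are essential in $\Sigma$, since otherwise $D$ could be
isotoped off $U$.

If $D$ separates, then $\hat D$ is an annulus.  Conversely, suppose
$\hat D$ is an annulus.  One boundary curve passes through $u$ and the
other through $u'$.  Both are essential on $\bdd X^+$, because an
innermost inessential one would give an inessential arc of $\bdd
D\cap\Sigma$.  They therefore cobound an annulus on $\bdd X^+$.  Its
union with $\hat D$ is a closed surface in $S^3$, so $\hat D$ and $D$
are separating.

In either case the copies of $D$ and the rectangles of $U$ on $\bdd W$
form an annulus $A$, which corresponds to a component of the frontier of
$N(\hat D)$.  The components of $\bdd W-A$ come from cutting $\Sigma$
along arcs, so they are $\pi_1$-injective in $W$.  Hence the core of $A$
is essential on $\bdd W$ and is not a meridian.  If it ran once along
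$W$, some meridian disk of $W$ would cross $A$ in a single arc, lying in
$U$.  This contradicts Lemma 3.1.  So $A$ runs at least twice along $W$.

Thus $X^+$ is the union of two solid tori along an annulus which runs at
least twice along each.  In case (2) one of them is $N(\hat D)$, along
which it runs exactly twice.  This gives the Seifert fibration.  Since
filling along $m$ yields $S^3$, the orders of the singular fibers are
coprime and $m$ has distance one from the fiber.  The remaining
assertions follow. \qed

An arc on $P$ joining $u$ to $v$ will be said to have {\it type\/} $uv$,
and similarly for the other pairs of punctures.

\begin{prop}
  Let $G\subset X$ be flat of degree $n$.  The ends of the strings can
  be named so that, for some integers $x,y\geq0$ with $x+y=n/2$ and $x$
  even, the following holds.  The arcs of $G\cap U$ and of $G\cap V$
  fall into blocks, in the cyclic orders below, and are continued on $P$
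  by arcs of the types shown.
  $$
  \begin{array}{c|cccc}
    \mbox{size of block on }U & x & y & y & x\\ \hline
    \mbox{type at }u  & uu' & uv' & uv & uv\\
    \mbox{type at }u' & u'v' & u'v' & u'v & uu'
  \end{array}
  $$
  $$
  \begin{array}{c|cccc}
    \mbox{size of block on }V & y & x & y & x\\ \hline
    \mbox{type at }v  & uv & uv & u'v & vv'\\
    \mbox{type at }v' & uv' & u'v' & u'v' & vv'
  \end{array}
  $$
  If $x>0$, then $G$ contains $x$ parallel copies of a nonseparating
  product disk $D$, and there is a homeomorphism from the tangle to some
  $T_q$ with $|q|\geq3$ which takes $D$ to $\Omega\cap X$.
\end{prop}

\proof There are exactly $n/2$ product disks in $G$, and $|\bdd G\cap
m|=n$.  We will determine the isotopy class of $\bdd G$ on $\bdd X$.
Since $\bdd G$ meets the cores of $U$ and $V$ minimally, the uniqueness
of minimal position allows us to read the tables from any representative
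satisfying (a).

\medskip\noindent
{\sc Case 1.} {\it Every disk of $G$ separates $X$.}

Let $D$ be one of them.  Any other separates the solid torus $W$ of
$X|D$ in which it lies.  Its boundary therefore bounds a disk on $\bdd
W$, which must contain the copy of $D$.  So all the disks are parallel.
By Lemma 4.1(1) each meets $m$ at least twice.  A boundary curve of an
annulus of $G$ is essential and misses $U\cup D$, so it is isotopic to a
fiber of $X^+$ and meets $m$.  Counting the points of $\bdd G\cap m$, we
see that there are no annuli, and that each arc of $\bdd D\cap\Sigma$
crosses $V$ exactly once.

Being separating, $\bdd D$ crosses each of $U,V$ once in each direction.
So it runs on $P$ from $u$ to $v$, across $V$, on $P$ from $v'$ to $u$,
across $U$, on $P$ from $u'$ to $v'$, across $V$, on $P$ from $v$ to
$u'$, and across $U$.  This gives the tables with $x=0$ and $y=n/2$.

\medskip\noindent
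{\sc Case 2.} {\it Some disk of $G$ does not separate $X$.}

Choose such a disk $D$ with $|\bdd D\cap m|$ least.  This number is odd.
If it were at least three, every disk of $G$ would meet $m$ at least
twice, and we would have $|\bdd G\cap m|>n$.  So $\bdd D$ crosses $V$
once.  Extending $\hat D$ radially across $N(t_V)$ gives a M\"obius band
as in Lemma 2.2, whose exterior is the solid torus $W=X|D$.  Hence the
tangle is some $T_q$, and $|q|\geq 3$ because $X^+$ is not a solid
torus.

The annulus $A\subset\bdd W$ consists of two copies $D_\pm$ of $D$ and
two rectangles of $U$.  Let $D'$ be another disk of $G$.  It crosses $A$
only twice, so by Lemma 4.1(2) its boundary bounds a disk on $\bdd W$.
That disk meets $A$ in a rectangle containing one or both of $D_\pm$.
In the first case $D'$ is parallel to $D$.  In the second, $D'$ is the
band sum of $D_+$ and $D_-$ along one of the two rectangles of $U$.
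Only one of these two band sums can occur in $G$.  Otherwise the
corresponding disks on $\bdd W$ would be nested, and the larger would
contain a core of $A$.  Finally, each boundary curve of an annulus of
$G$ is a core of $\bdd W-A$.  Say $G$ consists of $x$ copies of $D$, $y$
copies of a band sum $D'$, and $z$ annuli.

To draw these curves, choose coordinates
\begin{equation}
  N(\hat D)=\big(\R\times[-1,1]\times[-1,1]\big)\big/\,
  (\theta,h,s)\sim(\theta+1,-h,-s)
\end{equation}
with $\hat D=\{s=0\}$ and $t_U=\{\theta=s=0\}$.  Then $N(\hat D)\cap\bdd
X^+$ is the annulus $h=1$, with coordinates $(\theta,s)\in
(\R/2\Z)\times[-1,1]$.  On it $u=(0,0)$ and $u'=(1,0)$, and we may take
$m$ to cross it along $\theta=-1/2$.  Let $v$ be the side of $m$ facing
$u$, and $v'$ the side facing $u'$.  Crossing $U$ takes the direction
$(\xi,\eta)$ at $u$ to the direction $(\xi,-\eta)$ at $u'$.

The curve $\bdd D$ meets $\Sigma$ in the two arcs of $s=0$.  After
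changing the sign of $s$ if necessary, $\bdd D'$ meets $\Sigma$ in a
loop at $u$ going once around the annulus in $s>0$, and a loop at $u'$
going once around in $s<0$.  The $2z$ boundary curves of the annuli lie
outside $N(\hat D)$ and cross $m$ once each.  All the resulting arcs on
$P$ join distinct punctures, so this representative is in minimal
position.  Counting arcs on $U$ and on $V$ gives
$$2x+2y=n=x+2y+2z,$$
so $x=2z$.  The first table is read by going around $u$ from the
direction of increasing $\theta$ towards $s>0$.  The second is read by
going along $m$ in the direction of decreasing $s$. \qed

\section{Boundary slopes of flat surfaces}

Let $F$ be the punctured torus of Lemma 3.4, and let $x_i,y_i$ be the
numbers given by Proposition 4.2 for $F\cap X_i$.

\begin{lemma}
  $y_1=y_2=0$.
\end{lemma}

\proof Give an arc of $F\cap P$ the color $\alpha$ if it has type $12$
or $34$, the color $\beta$ if it has type $23$ or $41$, and the color
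$\gamma$ if it has type $13$ or $24$.  By the tables, the numbers
$a,b,c$ of arcs of these colors at a puncture are the same for all four
punctures, and
$$a=x_1,\quad \{b,c\}=\{n/2,\,y_1\},\qquad b=x_2,\quad
\{a,c\}=\{n/2,\,y_2\}.$$
If $c\neq n/2$, then $a=b=n/2$ and the lemma follows.

Suppose $c=n/2$.  Then $b=y_1$, $a=y_2$ and $a+b=n/2$.  We may assume
that in both tangles the arcs of types $uv$ and $u'v'$ have color
$\gamma$.  This is forced if $y_i<n/2$.  If $y_i=n/2$, then $x_i=0$, and
the tables remain valid when the names $v,v'$ are exchanged.

Since $\delta$ is an integer, each component of $\bdd F$ meets each
circle of $\bdd P$ once.  Label these components by $\Z/n\Z$ in the
order in which they occur on $\bdd E(K)$.  Let $I_j$ be the set of
labels at which arcs of color $\gamma$ end on circle $j$.  By the tables
$I_j$ is an interval of length $n/2$, so no nonzero translation
preserves it.  The first table shows that $I_2$ is the complement of
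both $I_1$ and $I_3$.  Thus $I_1=I_3$.

The second table shows that on crossing $V_i$, in either direction, the
interval moves $y_i$ steps into the adjacent block of type $u'v$ or
$uv'$ at the starting end.  Hence $I_4$ is obtained from $I_3$ by moving
$b$ steps into the block of color $\beta$ on circle $3$.  It is also
obtained from $I_1$ by moving $a$ steps into the block of color $\alpha$
on circle $1$.  If $ab=0$, one of these translations is by $0$ and the
other by $n/2$, a contradiction.

If $ab\neq0$, choose one arc of each of the six types.  They form a
tetrahedral graph on $S$.  This graph has a symmetry $(1\,3)(2\,4)$
preserving the colors and the orientation of $S$.  Also $K$ crosses $S$
in the same direction at $1$ and $3$.  So the three colors occur in the
same cyclic order, with respect to the labels, on circles $1$ and $3$.
The two translations therefore have opposite directions, and $a+b\equiv
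0$ mod $n$.  This contradicts $a+b=n/2$. \qed

Consider now the knot $K(p,q)$, and let $\Omega_1,\Omega_2$ be the
M\"obius bands in its two tangles.  Along each string the band
determines a line normal to the string, and at the endpoints this line
is tangent to $C$.  We obtain a normal line field on the knot, and hence
a 1-manifold $\Lambda$ on the boundary of its exterior which meets each
meridian twice.  On $U_i$ it consists of the two arcs of $\Omega_i\cap
U_i$.  On $V_i$ it consists of $\Omega_i\cap V_i$ and a parallel arc.

\begin{lemma}
  $\Lambda$ consists of two curves of slope $(p+q)/2$.
\end{lemma}

\proof Draw the two tangle diagrams on complementary disks of a sphere.
In each ribbon the two outer strands are oriented in the same direction,
and the middle strand in the opposite direction.  A right-handed half
twist thus gives one positive and two negative crossings, and the
diagram has writhe $-(p+q)$.  Outside the ribbons the line field is that
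of the blackboard framing.  Inside, it makes a right-handed half turn
about each of the three strands for each right-handed half twist.  The
total is $3(p+q)$ half turns, an even number.  So $\Lambda$ has two
components, each linking the knot $-(p+q)+\frac32(p+q)$ times. \qed

\begin{prop}
  If $K(\delta)$ is toroidal, then the tangles cut off by $S$ are
  homeomorphic to $T_p$ and $T_q$ for some odd $p,q$ with
  $|p|,|q|\geq3$, the knot $K$ is isotopic to $K(p,q)$, and
  $\delta=(p+q)/2$.  Moreover $|\bdd F|$ is divisible by four.
\end{prop}

\proof By Lemma 5.1, $x_1=x_2=n/2$, and by Proposition 4.2 this number
is even.  The arcs of $F\cap P$ form four families of $n/2$ parallel
arcs, of types $12$, $23$, $34$ and $41$.  In the middle of each family
draw a parallel arc with $n/4$ arcs on either side.  Extended to the
points of $K\cap S$, these four arcs form a circle $C\subset S$.

Let $D_i$ be a disk in the middle of the $n/2$ parallel disks of $F\cap
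X_i$, meeting $P$ in three arcs of $C$.  Proposition 4.2 identifies the
tangles with $T_p$ and $T_q$ so that $D_i=\Omega_i\cap X_i$.  Three arcs
of $C$ then lie on the equator of each tangle.  We may assume that the
fourth does too, since the other three determine it up to isotopy.  Thus
the gluing is that of Definition 2.3, and $K=K(p,q)$.

The middle arcs of the blocks on the annuli $U_i,V_i$ join up to a
closed 1-manifold disjoint from $\bdd F$.  It meets $\bdd P$ in
$C\cap\bdd P$ and contains $\Omega_i\cap(U_i\cup V_i)$, so it is
isotopic to $\Lambda$.  By Lemma 5.2, $\delta=(p+q)/2$. \qed

\section{The surgered manifolds}

Let $K=K(p,q)$ with $|p|,|q|\geq 3$, and let $\delta=(p+q)/2$.  Let
$U_i$ be the annulus around the unknotted string of the $i$th tangle,
and number the punctures as in Section 3.  Using the symmetries of the
tangles, we may assume that in each of them $K$ runs from $u$ to $u'$
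and from $v'$ to $v$.

Put $D_i=\Omega_i\cap X_i$, and give $N(\hat D_i)\subset X_i^+$ the
coordinates (1).  Let $G_i$ consist of the frontier annulus $A_i$ of
$N(\hat D_i)$ and the two copies $s=\pm\epsilon$ of $D_i$.  This surface
cuts $X_i$ into three pieces:

(i) a ball $R_i=D_i\times[-\epsilon,\epsilon]$;

(ii) a solid torus $W_i$ outside $N(\hat D_i)$, along which $A_i$ runs
$|p|$ times if $i=1$ and $|q|$ times if $i=2$;

(iii) a solid torus $Y_i=X_i\cap\{\epsilon\leq|s|\leq1\}$.

We may arrange that both $G_i$ meet $P$ in the frontier of a
neighborhood of $C\cap P$.  This neighborhood consists of four
rectangles $e_{12},e_{23},e_{34},e_{41}$, and the rest of $P$ is the
pair of disks $Y_1\cap Y_2$.  We have
$$R_1\cap R_2=e_{12}\cup e_{23},\qquad W_1\cap R_2=e_{34},\qquad
R_1\cap W_2=e_{41}.$$
The boundary of $G_1\cup G_2$ is the boundary of a neighborhood of
$\Lambda$ in $\bdd E(K)$.  By Lemma 5.2 it consists of four curves of
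slope $\delta$.  Cap them off with meridian disks of the surgery solid
torus, to get a closed surface $\hat F\subset K(\delta)$.  The disks cut
that solid torus into four 2-handles.  Thus $\hat F$ separates
$K(\delta)$ into two parts.  One is the union $M'$ of the $R_i$, the
$W_i$ and the two 2-handles attached along $\Lambda$.  The other is the
union $M''$ of $Y_1\cup Y_2$ and the remaining two 2-handles.

\begin{lemma}
  $M'$ is a Seifert fiber space over the disk with two singular fibers,
  of orders $|p|$ and $|q|$.  In particular $\hat F$ is a torus,
  incompressible in $M'$.
\end{lemma}

\proof The union $R=R_1\cup R_2$ is a solid torus with meridian disk
$e_{12}$.  One component of $\Lambda$ crosses $V_1$ on $\bdd W_1$.  The
rest of it runs from $e_{34}$ along $R_2$ to $e_{12}$, along $R_1$ to
$e_{23}$, and along $R_2$ back to $e_{34}$.  The other component crosses
$V_2$ on $\bdd W_2$.  The rest of it runs from $e_{41}$ along $R_1$ to
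$e_{12}$, along $R_2$ to $e_{23}$, and along $R_1$ back to $e_{41}$.

Each of the two 2-handles thus meets $R$ in one disk, so their union
with $R$ is a solid torus $R^+$.  It meets $W_i$ in the annulus of $\bdd
W_i$ complementary to $A_i$.  Pushing the core of this annulus across
the 2-handle gives a loop in $R$ which passes through $e_{12}$ once.  So
the two annuli are longitudinal on $R^+$, while they run $|p|$ and $|q|$
times along $W_1$ and $W_2$.  The lemma follows. \qed

\begin{lemma}
  $M''$ is homeomorphic to the figure-eight knot exterior.
\end{lemma}

\proof Apart from two shallow grooves along $U_i$, the solid torus $Y_i$
is the set $\theta\in\R/2\Z$, $|h|\leq1$, $\epsilon\leq s\leq1$.  In its
universal cover the two disks of $Y_i\cap P$ lift to disks $Q_k$,
$k\in\Z$.  The disk $Q_k$ lies in the face $h=(-1)^k$, and meets the
lifts of $v,u,u',v'$ at
$$\theta=k-\tfrac12,\quad k,\quad k+1,\quad k+\tfrac32,$$
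respectively.  Therefore crossing $U_i$ from $u$ to $u'$ leads from
$Q_k$ to $Q_{k-1}$, and crossing $V_i$ from $v'$ to $v$ leads from $Q_k$
to $Q_{k+2}$.

Collapse each of the two disks to a vertex, and $Y_i$ to a circle made
of two edges.  Orient these edges by increasing $\theta$ and label both
$g_i$.  This is a homotopy equivalence from $Y_1\cup Y_2$ to the double
cover of a wedge of two circles in which both $g_1$ and $g_2$ exchange
the sheets.  The attaching curves of the two 2-handles cross
$U_1,U_2,V_1,V_2$ in turn, starting from different disks.  So they are
the two lifts of the loop $g_1^{-1}g_2^{-1}g_1^2g_2^2$.  Hence
$\pi_1(M'')$ is the subgroup of words of even length in
$$\Gamma=\langle\, g_1,g_2\mid g_1^2g_2^2=g_2g_1\,\rangle,$$
which is the well-known group of the Gieseking manifold.

Put $w_k=g_1^k(g_1g_2)g_1^{-k}$.  The relation becomes $w_1w_0=w_{-1}$.
So $\Gamma$ is the semidirect product of the free group on $w_0,w_1$
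with $\langle g_1\rangle$, where $g_1^{-1}$ acts by $w_0\mapsto w_1w_0$,
$w_1\mapsto w_0$.  The subgroup $\pi_1(M'')$ is generated by
$w_0,w_1,g_1^2$.  It is the mapping torus of an automorphism of this
free group whose matrix on homology is
$$\begin{pmatrix}1&1\\1&0\end{pmatrix}^2=
\begin{pmatrix}2&1\\1&1\end{pmatrix}.$$
In rank two the matrix determines the outer automorphism, so
$\pi_1(M'')$ is the figure-eight knot group.

This group has no infinite cyclic free factor, so $\hat F$ is
incompressible in $M''$, and by Lemma 6.1 in $K(\delta)$.  The manifold
$K(\delta)$ is irreducible by Lemma 2.4 and the proof of Lemma 3.2,
hence so is $M''$.  By Stallings' fibration theorem [St], $M''$ fibers
over the circle, with fiber group free of rank two and with the above
monodromy.  As the matrix has infinite order, the fiber is a
once-punctured torus rather than a pair of pants.  This bundle is the
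figure-eight knot exterior. \qed

\noindent {\bf Proof of Theorem 1.1.}  If $K(\delta)$ is not hyperbolic,
it is toroidal by Lemma 3.2, and $(K,\delta)$ has the stated form by
Proposition 5.3.  Conversely, Lemmas 6.1 and 6.2 show that $(p+q)/2$
surgery on $K(p,q)$ contains the incompressible torus $\hat F$. \qed

\noindent {\bf Proof of Theorem 1.2.}  (1) By Lemma 2.4 the knot is
hyperbolic, and its gluing sphere is a Conway sphere.  Apply Lemma 3.2
and Proposition 5.3 to this sphere.  Any exceptional slope equals
$(p'+q')/2$, where $T_{p'}\cong T_p$ and $T_{q'}\cong T_q$.  The knot
types of the strings give $p'=p$ and $q'=q$.

(2) The decomposition is given by Lemmas 6.1 and 6.2.  The torus $\hat
F$ meets the core of the surgery four times.  By Proposition 5.3 the
least possible number is a positive multiple of four.

(3) We saw in Section 2 that $K(p,q)=K(q,p)$.  By (1) the knot
determines $p+q$.  By (2) and the uniqueness of the JSJ decomposition it
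determines the unordered pair $\{|p|,|q|\}$.  These data determine
$\{p,q\}$.

In the braid group,
$(\sigma_1\sigma_2\sigma_1)^3=\sigma_1^2\,(\sigma_2\sigma_1^3\sigma_2)\,
\sigma_1^2$.  Closing the third strand turns the two letters $\sigma_2$
into a clasp.  So $T_{\pm3}$ is a sum of two rational tangles, with
denominators $3$ and $2$, with a full twist added above and below.  Thus
$K(3,3)$, $K(3,-3)$ and $K(-3,-3)$ are three distinct arborescent knots
having a Conway sphere and an exceptional surgery.  By [Wu2, Theorem
1.1] there are no others. \qed

\end{document}
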